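\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}\newcommand{\A}{\mathbb A}
\newcommand{\Ric}{\operatorname{Ric}}\newcommand{\II}{\mathrm{II}}
\newcommand{\SO}{\operatorname{SO}}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{cor*}{Corollary}

\begin{document}

\title{Ricci positive metrics in dimensions eight and sixteen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed 2-connected 8-manifold admits a metric of positive Ricci curvature if and only if its $\hat A$-genus vanishes. The same holds for 7-connected 16-manifolds up to connected sum with a homotopy sphere, and a conjecture of Crowley and Wraith follows in all dimensions divisible by eight. The metrics are lifted along $S^1$ and $S^3$ actions with fixed points. In dimension eight we construct the action on the complement of finitely many copies of one standard piece.
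\end{abstract}

\maketitle

A closed simply connected manifold of dimension at least five has a metric of positive scalar curvature unless it is spin with nonzero $\alpha$-invariant \cite{GL}, \cite{St}. Whether the same is true of positive Ricci curvature is a basic open problem. No further obstruction is known, but neither is a surgery theorem like the one behind the scalar curvature classification.

The natural first test is a manifold with few homology groups. Crowley and Wraith \cite{CW} proved that every closed 2-connected 7-manifold admits $\Ric>0$. In that dimension $\alpha$ is always zero. We solve the problem for 2-connected manifolds of the next dimension, where $\alpha$ is the $\hat A$-genus. All manifolds and actions are smooth.

\begin{main}\label{eight}
A closed 2-connected 8-manifold $M$ admits a metric of positive Ricci curvature if and only if $\hat A(M)=0$.
\end{main}

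\noindent There is no restriction on the torsion, the intersection form or the smooth structure. To see how large the class is, let $L$ be any unimodular lattice and $\chi\in L$ a characteristic vector with $\chi^2=\operatorname{sign}(L)$. By \cite{Wa} and \cite{EK} there is a closed 3-connected 8-manifold with intersection form $L$, $p_1=2\chi$ and $\hat A=0$. We may take $E_8$ with twice a root, or the Leech lattice with twice a vector of square 6.

The closed 2-connected manifolds of dimensions 5 and 6 are $S^5$ and $\#^kS^3\times S^3$, and these admit $\Ric>0$ \cite{SY}. Together with \cite{CW} this gives:

\begin{cor*}
A closed 2-connected manifold of dimension $5$, $6$, $7$ or $8$ admits positive Ricci curvature if and only if it admits positive scalar curvature.
\end{cor*}

Our second theorem is an octonionic version of the first.

\begin{main}\label{sixteen}
Let $M$ be a closed 7-connected 16-manifold. Then $M\#\Sigma$ admits a metric of positive Ricci curvature for some homotopy sphere $\Sigma$ if and only if $\hat A(M)=0$.
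\end{main}

A closed manifold of dimension $2m$ or $2m+1$ is called highly connected if it is $(m-1)$-connected. Crowley and Wraith conjectured that a highly connected manifold with positive scalar curvature and vanishing Witten genus admits $\Ric>0$ after connected sum with a homotopy sphere \cite[Conjecture 1.2]{CW}. In dimension $8k\geq24$ those hypotheses force the signature to vanish, and the manifold is standard. So we obtain:

\begin{cor*}
The Crowley--Wraith conjecture holds in every dimension divisible by eight.
\end{cor*}

Theorem \ref{eight} rests on a topological result. Call an action of $S^1$ (respectively $S^3$) \emph{of Hopf type} if it has fixed points, is free away from them, and its normal representation at each fixed point is scalar multiplication on $\mathbb C^2$ (respectively $\mathbb H^2$). The orbit space is then a smooth manifold. Let $Z$ be the result of surgery on $S^1\times S^2\times D^5$ along $\{1\}\times S^2\times\{0\}$ with the product framing. Let $X_j$ be the interior connected sum of $j$ copies of $S^2\times D^5$, with $X_0=S^7$.

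\begin{main}\label{top}
Let $M$ be a closed 2-connected 8-manifold with $\hat A(M)=0$. Then for some $j\geq0$ there is a compact manifold $E$ with an $S^1$ action of Hopf type, with $E/S^1=X_j$ and $\partial E=S^1\times\partial X_j$, such that $M$ is obtained by attaching a copy of $Z$ to each component $S^1\times S^2\times S^4$ of $\partial E$.
\end{main}

We next describe the closest earlier work. Sha and Yang \cite{SY} showed that $\Ric>0$ survives surgery on a small round sphere with a standard neighborhood. Wraith extended this to boundaries of simply connected plumbings, including the exotic 8-sphere \cite{Wr}, and this is the geometric input of \cite{CW}. Such manifolds have signature zero. Building on Perelman \cite{Pe}, Burdick \cite{Bu} and Reiser \cite{Re} treated connected sums of projective spaces and linear sphere bundles over spheres. The only definite forms arising from those connected sums are diagonal. G.~H\"ohn and P.~H\"ohn \cite{HH} showed that Ricci positive manifolds span the kernel of $\hat A$ in rational spin bordism, which does not decide the question for a given manifold.

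Our starting point is the strategy of Goodman \cite{Go}. He determined which 5-manifolds with fundamental group $\Z_2$ admit free $S^1$ actions with simply connected quotients, and lifted Ricci positive metrics from standard quotients by \cite{GPT}. A free action forces the signature to vanish, so we allow fixed points. The models are the actions on $\mathbb HP^2$ and $\mathbb OP^2$ with orbit spaces $S^7$ and $S^{13}$ studied by Atiyah and Berndt \cite{AB}. The lifting theorem of Searle and Wilhelm \cite{SW} does not apply, since it excludes circles and starts from a quotient metric, which is singular along the fixed set.

The proof of Theorem \ref{eight} goes as follows. By a bordism argument, $M$ is obtained from a standard manifold with an action of Hopf type by surgery on a link of 4-spheres. We make the link invariant. Equivariant surgery then changes the fixed set but essentially leaves the orbit space alone. An invariant 4-sphere meets the 4-dimensional fixed set in an embedded 2-sphere, and there the Whitney trick is not available. We add summands $S^2\times S^6$, which supply dual spheres in the fixed set, and remove them again by surgeries that are not equivariant. This produces the pieces $Z$. In dimension 16 they are not needed.

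We then lift $\Ric>0$ from the orbit space, using the Taub--NUT metric \cite{GH} normal to the fixed set. For isolated fixed points in dimension four, Taub--NUT models are used in \cite{Fo} and \cite{BNS}. Finally we extend the metric over the pieces $Z$ with warped products. The argument uses $\pi_2(M)=0$, and the problem for general simply connected manifolds remains open.

In Section \ref{actions} we construct the actions and prove Theorem \ref{top}. In Section \ref{necks} we put metrics on $X_j$ and $Z$. In Section \ref{proofs} we state the lifting theorem and deduce Theorems \ref{eight} and \ref{sixteen} and the second corollary. Section \ref{mandc} contains the proof of the lifting theorem.

\section{$S^1$ and $S^3$ actions on manifolds of dimension 8 and 16}\label{actions}

Let $\K$ be $\mathbb C$ or $\mathbb H$, let $n=\dim_\R\K$, and let $G=S(\K)$ be the group of unit scalars. The Hopf map identifies $\K^2/G$ with $\R^{n+1}$, sending $x$ to a vector of length $|x|^2$. So the orbit space of an action of Hopf type is a smooth manifold containing the fixed set in codimension $n+1$.

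Let $\A=\K\oplus\K$ with the product $(a,b)(c,d)=(ac-\bar db,\,da+b\bar c)$. Thus $\A$ is $\mathbb H$ or $\mathbb O$, and $G$ acts on it by the automorphisms $z(a,b)=(a,zb)$. As a representation, $\A=\R^n\oplus\K$.

The hemisphere $D^i=\{(x,s)\in S(\R^i\oplus\K): s\in[0,1]\}$ meets every orbit of $S(\R^i\oplus\K)$ exactly once, and its boundary is the fixed set. Hence for any $G$-space $Y$, a map $\phi:(D^i,S^{i-1})\to(Y,Y^G)$ extends uniquely to an equivariant map $\hat\phi:S(\R^i\oplus\K)\to Y$. We call $\hat\phi$ the \emph{sweep} of $\phi$. For $i\geq2$, sweeping is a homomorphism
\[\pi_i(Y,Y^G)\to\pi_{i+n-1}(Y).\]
Suppose $n=2$ and $\iota:(D^3,S^2)\to(S(\A),1)$ has degree one. Then $\hat\iota$ is the image of the generator of $\pi_1\SO(3)$ under the $J$-homomorphism, so
\begin{equation}\label{eta}
[\hat\iota]=\eta\neq0\in\pi_4(S^3).
\end{equation}

We will identify orbit spaces with the following observation. Let $P$ be a compact $4n$-manifold with an action of Hopf type and simply connected boundary. Suppose $P$ deformation retracts equivariantly to a point or to a sphere $S(\R^i\oplus\K)$. Then $P/G$ is contractible with simply connected boundary, so it is a disc by the $h$-cobordism theorem. This applies to both $S(\R\oplus\A)\times D(\A)$ and $D(\R\oplus\A)\times S(\A)$. We call the replacement of the first by the second an \emph{equivariant surgery}. It preserves the Hopf type and changes the orbit space only by connected sum with a homotopy sphere.

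\begin{lem}\label{link}
Let $M$ be a closed 2-connected 8-manifold $(n=2)$ or a closed 7-connected 16-manifold $(n=4)$ with $\hat A(M)=0$. Then $M$ is obtained by surgery on a framed link of $2n$-spheres in a manifold $M_1$ which is a connected sum of copies of $\pm\A P^2$ and of linear $S^{2n}$ bundles over $S^{2n}$.
\end{lem}

\begin{proof}
The groups $\Omega_8^{\rm Spin}$ and $\Omega_{16}^{\rm String}$ are isomorphic to $\Z^2$ \cite{Mi}, \cite{Gi}, \cite{HR}, and $\hat A$ is nonzero on both. Its kernel is therefore infinite cyclic. The kernel contains $\A P^2$, which has signature one and so generates it. Thus there is a spin, respectively string, bordism $W$ from a connected sum $M_0$ of copies of $\pm\A P^2$ (possibly a sphere) to $M$. After surgery in the interior, $W$ is $(2n-1)$-connected.

Now $H_i(W,M_0)=H_i(W,M)=0$ for $i<2n$. By duality $H_i(W,M_0)=0$ for $i>2n+1$, and $H_{2n+1}(W,M_0)$ is free. By \cite{Sm}, $W$ is built on $M_0$ with handles of index $2n$ and $2n+1$ only. The $2n$-handles are attached along null-homotopic spheres, which form a trivial link by general position. Each of them adds a linear $S^{2n}$ bundle over $S^{2n}$ as a connected summand. Let $M_1$ be the level between the two sets of handles.
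\end{proof}

\begin{lem}\label{model}
$M_1$ admits an action of Hopf type whose orbit space is a homotopy sphere and whose fixed set $F_1$ is $(n-1)$-connected, with $b_n(F_1)=b_{2n}(M_1)$.
\end{lem}

\begin{proof}
The action on $\A$ induces an action of Hopf type on $\A P^2$ with fixed set $\K P^2$. Let $\xi_k$ be the bundle over $S(\R\oplus\A)$ with fiber $\A$ and clutching function $v\mapsto q^kv$, $q\in S(\A)$. It is an equivariant bundle because $G$ acts by automorphisms. Every linear $S^{2n}$ bundle over $S^{2n}$ is some $S(\R\oplus\xi_k)$, and its fixed set is an $S^n$ bundle over $S^n$. Each of these manifolds is the union of two invariant disc bundles over a point or over $S(\R\oplus\A)$, so its orbit space is a union of two discs. Now take equivariant connected sums at fixed points.
\end{proof}

\begin{lem}\label{frame}
Let $\xi$ be an equivariant vector bundle over $S(\R\oplus\A)$ whose fiber at a fixed point is $\A$. If $\xi$ is trivial then it is equivariantly trivial. If $n=2$, every trivialization is homotopic to an equivariant one.
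\end{lem}

\begin{proof}
Let $G$ act on $\SO(\A)=\SO(2n)$ by conjugation. The fixed subgroup is $\SO(n)\times G$. The bundle is clutched by a based equivariant map $S(\A)\to\SO(2n)$, that is, by the sweep of an element of $\pi_n(\SO(2n),\SO(n)\times G)$. Since $\pi_n\SO(2n)=0$, this group is the kernel of $\pi_{n-1}(\SO(n)\times G)\to\pi_{n-1}\SO(2n)$, which is $\Z^2$ in both cases. Sweeping maps it onto $\pi_{2n-1}\SO(2n)\cong\Z^2$, because the generators $q\mapsto(v\mapsto qv)$ and $q\mapsto(v\mapsto vq)$ are equivariant. So sweeping is also injective, which proves the first claim.

If $n=2$, then by \eqref{eta} left and right multiplication by $\hat\iota$ are equivariant maps $S^4\to\SO(4)$ generating $\pi_4\SO(4)=\Z_2^2$. A reflection in $\R^2\subset\A$ is equivariant as well. This proves the second claim.
\end{proof}

\begin{lem}\label{spheres}
Let $N^{4n}$ be closed and oriented, with $H_{n+1}(N)=0$ and an action of Hopf type whose fixed set $F$ is $(n-1)$-connected.
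\begin{itemize}
\item[a)] Suppose $\phi:(D^{n+1},S^n)\to(N,F)$ embeds $S^n$. After a homotopy relative to $S^n$, inside any given neighborhood of the image, $\hat\phi$ is a smooth embedding.
\item[b)] Sweeping null-homotopies defines a homomorphism
\[s:\ker(\pi_nF\to\pi_nN)\to H_{2n}(N).\]
For one orientation of $F$, it preserves intersection numbers.
\end{itemize}
\end{lem}

\begin{proof}
The normal bundle of $F$ has rank $2n$, so it has a unit section $e$ along $\phi|_{S^n}$. Deform $\phi$ to be radial in the direction $e$ near the boundary. Since $(n+1)+2n<4n$, the interior of the disc can be moved off $F$. Since $2(n+1)<3n+1=\dim N/G$, its projection to $N/G$ can be perturbed to an embedding, and the perturbation lifts to $N$. Then $\hat\phi$ is an embedding. Near $F$ its image is a disc bundle in the line bundle $\K e$. This proves a).

Two null-homotopies differ by some $\sigma\in\pi_{n+1}N$. The classes of their sweeps differ by the image of $[G]\times[\sigma]$ under the action, which is zero because $H_{n+1}(N)=0$. So $s$ is well defined. Represent two classes by transverse immersed spheres in $F$ and choose discs as above. We can arrange that $\K e\neq\K e'$ at each intersection point, and that the projected discs are otherwise disjoint. The two sweeps then meet transversely, at exactly those points. Any two distinct lines induce the same orientation on $\K^2$, so the signs agree.
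\end{proof}

\begin{lem}\label{exotic}
Let $E^{4n}$ have an action of Hopf type with orbit space $X\#\Sigma$, where $\Sigma$ is a homotopy sphere. Then for some homotopy sphere $\Sigma'$, the manifold $E\#\Sigma'$ has an action of Hopf type with orbit space $X$, unchanged near $\partial E$. If $n=2$ then $\Sigma'=S^8$.
\end{lem}

\begin{proof}
Choose a tube $G\times D^{3n+1}$ around a free orbit, inside a disc about a fixed point, and replace it with $G\times(-\Sigma\setminus\operatorname{int}D^{3n+1})$. The orbit space becomes $X$, and $E$ becomes $E\#\Sigma'$ with $\Sigma'$ homeomorphic to $S^{4n}$.

If $n=2$, then $\Sigma'$ is obtained from $S^1\times(-\Sigma)$ by surgery on $S^1\times\{\text{point}\}$. Every homotopy 7-sphere bounds a parallelizable manifold, say $-\Sigma=\partial P$. One of the two stable framings of $S^1$ gives a stable framing of $S^1\times P$ which extends over the trace of the surgery. So $\Sigma'\in bP_9$, and $bP_9=0$ \cite{KM}.
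\end{proof}

For the rest of this section $L_1,\dots,L_j\subset M_1$ is the framed link of Lemma \ref{link}, and $v_i=[L_i]\in H_{2n}(M_1)$. Note that $v_i\cdot v_k=0$ for all $i,k$.

\begin{thm}\label{top16}
Let $M$ be a closed 7-connected 16-manifold with $\hat A(M)=0$. Then for some homotopy sphere $\Sigma$, the manifold $M\#\Sigma$ has an $S^3$ action of Hopf type with orbit space $S^{13}$.
\end{thm}

\begin{proof}
By Lemmas \ref{model} and \ref{spheres}, $s:H_4(F_1)\to H_8(M_1)$ is an isometric map between unimodular lattices of equal rank. So it is an isomorphism. By the Whitney trick in the 8-manifold $F_1$, the classes $s^{-1}(v_i)$ are represented by disjoint embedded spheres. Apply Lemma \ref{spheres} a) to them in turn, choosing each disc in the complement of the earlier sweeps by general position. We obtain disjoint invariant spheres $K_i$ with $[K_i]=v_i$.

The normal bundle of an embedded 8-sphere in $M_1$ depends only on its homology class \cite{Wa}. So by Lemma \ref{frame} we can perform equivariant surgery on the $K_i$. Call the result $M'$. Since $M$ is 7-connected, the $v_i$ are a basis of a direct summand $V$ of $H_8(M_1)$. Hence $M'$ is 7-connected too, and $H_8(M)\cong V^\perp/V\cong H_8(M')$, compatibly with intersection forms and normal bundles. By Wall's classification \cite{Wa} these data determine the manifold up to connected sum with a homotopy sphere. Finally, $M'/S^3$ is a homotopy sphere, and we apply Lemma \ref{exotic}.
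\end{proof}

\begin{proof}[Proof of Theorem \ref{top}]
Let $S^1$ act on $S^2\times S^6$ through $S^6=S(\R^3\oplus\mathbb C^2)$. The fixed set is $S^2\times S^2$ and the orbit space is $S^2\times S^5$. Form the equivariant connected sum
\[N=M_1\#^j(S^2\times S^6),\qquad\text{with fixed set}\quad F=F_1\#^j(S^2\times S^2).\]
In each summand choose a point $y\in S^6$ which is not fixed, and remove an invariant tube $S^1\times S^2\times D^5$ around the orbit of $S^2\times\{y\}$. Call the result $E_1$. Its orbit space is the connected sum of $X_j$ with a homotopy sphere. Surgery on the spheres $S^2\times\{y\}$ turns $N$ back into $M_1$, so $M_1$ is the union of $E_1$ and $j$ copies of $Z$. Both ends of the trace of those surgeries induce isomorphisms on $H_4$. Thus two 4-cycles in $E_1$ are homologous in $M_1$ if and only if they are homologous in $N$.

We will isotope the framed link in $M_1$ to an invariant, equivariantly framed link in $E_1$. The theorem then follows from equivariant surgery and Lemma \ref{exotic}.

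\smallskip
\emph{Spheres in the fixed set.} Let $a_i=S^2\times\{\text{point}\}$ and $b_i=\{\text{point}\}\times S^2$ in the $i$th summand of $F$. The map $s$ for $N$ is defined on $H_2(F_1)$ and on each $b_i$. As before, it maps $H_2(F_1)$ isometrically onto $H_4(N)=H_4(M_1)$. Since $b_i$ is orthogonal to $H_2(F_1)$, it follows that $s(b_i)=0$. Let $u_i\in H_2(F_1)$ satisfy $s(u_i)=v_i$.

We claim that the classes $u_i+b_i$ are represented by disjoint embedded spheres $S_i\subset F$. This is Norman's trick \cite{No}. Represent the $u_i$ by immersed spheres in general position in $F_1$, and add kinks until each has signed self-intersection count zero. Tube the $i$th sphere to $b_i$ and call the result $S_i$. It meets $a_i$ once and misses the other $a_k$. For $i\leq k$, remove each double point between $S_i$ and $S_k$ by tubing the sheet of $S_k$, along an arc in $S_i$, to a parallel copy of $a_i$. This creates no new double point, and it changes $[S_k]$ by $\pm a_i$ according to the sign of the point. Since $u_i\cdot u_k=0$ the changes cancel, which proves the claim.

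\smallskip
\emph{Homotopy classes.} Suppose that $L_1,\dots,L_{k-1}$ have been moved to equivariantly framed sweeps in $E_1$ with fixed sets $S_1,\dots,S_{k-1}$. Let $C$ be their complement in $M_1$, and let $Y=C\cap\operatorname{int}E_1$. Then $Y$ is invariant and its fixed set is connected. By general position $S_k$ bounds a disc $\phi$ in $Y$. Its sweep has class $s(u_k+b_k)=v_k$. Since $H_5(M_1,C)=0$, the spheres $\hat\phi$ and $L_k$ are homologous in $C$.

The manifold $C$ is 2-connected, and $\pi_3C$ is generated by the meridians $m_i$ of $L_1,\dots,L_{k-1}$. Whitehead's exact sequence
\[\pi_3(C)\otimes\Z_2\xrightarrow{\ \circ\,\eta\ }\pi_4(C)\to H_4(C)\]
shows that $[L_k]-[\hat\phi]\in\pi_4C$ is a sum of some of the classes $m_i\circ\eta$. Taken at a fixed point of $L_i$, the meridian is an equivariant embedding $m_i:S(\A)\to Y$. By \eqref{eta}, adding $m_i\circ\iota$ to $\phi$ changes $[\hat\phi]$ by $m_i\circ\eta$. So we can choose $\phi$, still with boundary $S_k$, so that $\hat\phi$ is homotopic to $L_k$ in $C$. By Lemma \ref{spheres} we may also assume that $\hat\phi$ is an embedding.

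\smallskip
\emph{Isotopy and framing.} By Haefliger's theorem \cite{Ha}, homotopic embeddings of $S^p$ in a $(2p-m+2)$-connected $m$-manifold are isotopic if $2m>3(p+1)$. This applies to $C$ with $p=4$ and $m=8$. So an ambient isotopy compactly supported in $C$ carries $L_k$ to $\hat\phi$. By Lemma \ref{frame} its framing is homotopic to an equivariant one. This completes the induction.
\end{proof}

\section{Necks and caps}\label{necks}

Second fundamental forms are taken with respect to the outward normal, so that the unit ball has $\II=1$. We write $S^p(a)$ for the round sphere of radius $a$. We will use Perelman's gluing theorem repeatedly; see \cite{BWW} for a detailed proof.

\begin{thm}[\cite{Pe}]\label{glue}
Suppose two compact manifolds with $\Ric>0$ are glued along boundary components by an isometry, and $\II_1+\II_2>0$. Then the union has a smooth metric with $\Ric>0$ which agrees with the given metrics outside an arbitrarily small neighborhood of the seam.
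\end{thm}

The Ricci tensor of $dt^2+\sum f_i(t)^2g_{S^{n_i}}$ is diagonal. Its eigenvalues in the direction $\partial_t$ and on the $i$th sphere are
\begin{equation}\label{warp}
\Ric_t=-\sum_in_i\frac{f_i''}{f_i},\qquad
\Ric_{f_i}=(n_i-1)\frac{1-f_i'^2}{f_i^2}-\frac{f_i''}{f_i}-\frac{f_i'}{f_i}\sum_{l\neq i}n_l\frac{f_l'}{f_l}.
\end{equation}
Let $P$ be either a product bundle $S^p\times S^q\to S^p$ with $p,q\geq2$, or the Hopf bundle $S^7\to S^4$, in which case $(p,q)=(4,3)$. Let $g_{h,k}$ be the standard connection metric with base radius $h$ and fiber radius $k$. In the Hopf case $g_{1/2,1}$ is the unit sphere, and \eqref{warp} holds for $dt^2+g_{h,k}$ after subtracting $3k^2/8h^4$ from $\Ric_h$ and adding $k^2/4h^4$ to $\Ric_k$ \cite[9.70]{Be}.

The next lemma is a form of the Sha--Yang neck \cite{SY}. Changing a cone angle by means of a fiber of radius $t^\alpha$ is also done in \cite{HNW}.

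\begin{lem}\label{neck}
Let $0<\rho<\pi/2$ and $0<a,b\leq1/(p+q)$, with $b=2a$ in the Hopf case. For every sufficiently small $\delta>0$ there are $0<t_0<t_1<\rho$ and a metric $dt^2+g_{h,k}$ on $[t_0,t_1]\times P$ such that:
\begin{itemize}
\item[a)] $\Ric>0$, $\Ric_k\geq t^{-2}$, $h,k\leq t$, $th'/h\geq1$ and $k'>0$;
\item[b)] at $t_1$ we have $h=\sin\rho$, $h'>\cos\rho$ and $k=\delta$;
\item[c)] at $t_0$ we have $h=at_0$, $k=bt_0$ and $h'/h,\ k'/k\leq1/t_0$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $\sigma_1$ with $\sin\rho/\rho<\sigma_1<1$ and set $t_1=\sin\rho/\sigma_1$. Note that $\sigma_1>\max(a,\cos\rho)$. Choose $\alpha\in(0,1)$ with $q\alpha<(p-1)(\sigma_1^{-2}-1)$. Set
\[h=t\,\sigma(\log t),\qquad k=\delta(t/t_1)^\alpha,\]
where $\sigma$ is nondecreasing, equals $\sigma_1$ for $t$ near $t_1$, and equals $a$ for $t$ below some $t_*$. Up to errors that tend to zero with $|\sigma'|+|\sigma''|$, uniformly in $\delta$, \eqref{warp} gives
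\begin{gather*}
t^2\Ric_t=q\alpha(1-\alpha),\qquad t^2\Ric_h=(p-1)(\sigma^{-2}-1)-q\alpha,\\
t^2\Ric_k\geq(q-1)(t^2/k^2-1)-p.
\end{gather*}
Fix $\sigma$ varying so slowly that the first two quantities are positive and the third is at least 1 wherever $k/t\leq b$. For small $\delta$, the ratio $k/t$ is as small as we like on $[t_*,t_1]$. It increases to infinity as $t\to0$, and we let $t_0<t_*$ be the point where it equals $b$.

It remains to consider the extra term in $\Ric_h$ in the Hopf case. On $[t_*,t_1]$ it tends to zero with $\delta$. On $[t_0,t_*]$ we have $k\leq2h$, so $t^2\Ric_h\geq\frac32a^{-2}-6>0$.
\end{proof}

Say that a boundary component has \emph{type $(a,b)$} if, after rescaling the metric, it is isometric to $S^p(a)\times S^q(b)$ and has $\II\geq-1$. Part b) of the next lemma is the surgery theorem of \cite{SY}.

\begin{lem}\label{surgery}
Let $p,q\geq2$, let $0<a,b\leq1/(p+q)$, and let $B$ be a ball of radius $\rho<\pi/2$ in $S^{p+1}(1)$. There is $\delta_0>0$, depending only on these data, with the following property. Suppose a compact manifold with $\Ric>0$ contains $B\times S^q(\delta)$ isometrically in its interior, with $\delta<\delta_0$. Then:
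\begin{itemize}
\item[a)] the complement of the interior of $B\times S^q$ has a metric with $\Ric>0$ in which the new boundary component has type $(a,b)$;
\item[b)] the result of surgery on $B\times S^q$ has a metric with $\Ric>0$.
\end{itemize}
In both cases the metric is unchanged outside an arbitrarily small neighborhood of $B\times S^q$.
\end{lem}

\begin{proof}
The new boundary component has principal curvatures $-\cot\rho$ and $0$. So Theorem \ref{glue} attaches the neck of Lemma \ref{neck}, which proves a).

For b), take $h=c_1(1+c_2t^2)$ and $k=\sin t$ on $[0,1]$. For small $c_2$ and then small $c_1$, this is a metric on $S^p\times D^{q+1}$ with $\Ric>0$ and $\II>0$. Scale it down until $\II>1$ and the two boundary radii are at most $1/(p+q)$. Apply a) with these radii and glue.
\end{proof}

\begin{lem}\label{base}
For $0<a,b\leq1/6$, the manifold $X_j$ has a metric with $\Ric>0$ in which every boundary component $S^2\times S^4$ has type $(a,b)$.
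\end{lem}

\begin{proof}
Choose $j+1$ disjoint tubes $B\times S^4$ in $S^3(1)\times S^4(\delta)$. Surgery on one of them gives $S^7$. There the other $j$ form a trivial link with trivial framing, whose exterior is $X_j$. Apply Lemma \ref{surgery}.
\end{proof}

In the next lemma it is essential that $a$ and $b$ do not depend on $\ell$ and $\mu$.

\begin{lem}\label{cap}
There are $0<a,b\leq1/6$ such that for all $\ell,\mu>0$, the manifold $Z$ has a metric with $\Ric>0$ and boundary $S^1(\ell)\times S^2(a)\times S^4(b)$, whose second fundamental form is diagonal, at least $2$ on $S^2\times S^4$, and at least $-\mu$ on $S^1$.
\end{lem}

\begin{proof}
We use metrics $dt^2+f^2d\theta^2+h^2g_{S^2}+k^2g_{S^4}$ with $\theta\in\R/L\Z$. Their curvature does not depend on $L$, and we choose $L\geq1$ last.

\smallskip
\emph{The core.} Choose $k_0$ on $[0,1]$ with $k_0=t$ on $[0,\frac14]$, $k_0''<0$ on $(\frac14,1]$ and $k_0'>0$. Let
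\[f=\cos(\kappa t),\qquad h=\delta\beta(t),\qquad k=\kappa^{-1}\sin(\kappa k_0(t)),\]
where $\beta=1$ on $[0,\frac12]$, $\beta'\geq0$ and $\beta'(1)>0$. This is a metric on $S^1\times S^2\times D^5$. We fix $\beta$ close to 1 in $C^2$, and then take $\kappa$ and $\delta$ small.

Since $f'\leq0$ and $h',k'\geq0$, we have $\Ric_f\geq\kappa^2$. Since $\delta$ is small, $\Ric_h>0$. For $t\leq\frac12$ the metric is the product of $S^2(\delta)$ with a metric of positive sectional curvature, equal to $\kappa^2$ for $t\leq\frac14$. On $[\frac12,1]$, both $\Ric_t$ and $\Ric_k$ are strictly positive in the limit $\kappa=0$, $\beta=1$, so they remain positive. Thus $\Ric>0$. At $t=1$ we have $h,k\leq1$ and $f'/f=-\kappa\tan\kappa$. Also $h'/h,\ k'/k>\lambda$ there, for some $\lambda>0$ independent of $\kappa$ and $\delta$.

\smallskip
\emph{The collar.} Let $y=t+\log t$. On $[t_*,T]$ let $h$ and $k$ be constant multiples of $y$, and let $f$ be a constant multiple of $1+1/t$. Choose the constants so that the metric at $t_*$ is that of the boundary of the core. By \eqref{warp}, as $t\to\infty$,
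\[t^3\Ric_t\to4,\qquad t^3\Ric_f\to4,\qquad \Ric_h,\ \Ric_k\geq\frac{y(t_*)^2}{y^2}-O(t^{-2}),\]
uniformly in the constants. Fix $t_*$ so large that $\Ric>0$ for $t\geq t_*$ and $y'/y<\lambda$ at $t_*$. Next fix $\kappa$ so small that $\kappa\tan\kappa<1/(t_*^2+t_*)$. Then Theorem \ref{glue} attaches the collar to the core.

For any $L\geq1$, the region $t\leq\frac14$ contains the product of $S^2(\delta)$ with a 6-ball of radius $\frac15$ and curvature $\kappa^2$. Fix $\delta$ so small that Lemma \ref{surgery} b) applies to this product after rescaling. The surgery gives a metric on $Z$.

\smallskip
\emph{The boundary.} Multiply all lengths by $c\,y(t_*)/y(T)$. The boundary spheres then have radii $a=ch_1$ and $b=ck_1$, where $h_1,k_1$ are the boundary radii of the core. Their principal curvature is $y'(T)/(c\,y(t_*))$. Since $y'\geq1$, we can fix $c$, independently of $T$, so that $a,b\leq1/6$ and this curvature is at least 2.

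As $T\to\infty$, the principal curvature of the circle is $O(1/T)$ and its length is $O(L/T)$. So for large $T$ that curvature is at least $-\mu$, and there is $L\geq1$ for which the circle has radius $\ell$.
\end{proof}

\section{Positive Ricci curvature in dimensions divisible by eight}\label{proofs}

The following theorem, proved in Section \ref{mandc}, extends the lifting theorems for principal bundles in \cite{Na} and \cite{GPT} to actions of Hopf type. Nothing is assumed about the topology of the fixed set or about its embedding.

\begin{thm}\label{lift}
Let $G=S^1$ or $S^3$ act on a compact connected manifold $E$. Assume the action is of Hopf type, with fixed set of positive dimension contained in the interior. Suppose $X=E/G$ has a metric $g$ with $\Ric>0$.
\begin{itemize}
\item[a)] If $E$ is closed, it admits a metric with $\Ric>0$.
\item[b)] If $G=S^1$ and $\partial E=S^1\times\partial X$, then $E$ admits a metric with $\Ric>0$ in which $\partial E$ is the Riemannian product of a circle with $(\partial X,g)$. Its second fundamental form is the direct sum of that of $g$ and a positive form in the circle direction.
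\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{eight}]
$M$ is spin, so the condition $\hat A(M)=0$ is necessary by Lichnerowicz's theorem \cite{Li}. Assume it holds, and decompose $M$ as in Theorem \ref{top}. Take $a,b$ from Lemma \ref{cap}, give $X_j$ the metric of Lemma \ref{base}, and lift it to $E$ by Theorem \ref{lift}.

After rescaling, a given component of $\partial E$ is $S^1(\ell)\times S^2(a)\times S^4(b)$ for some $\ell$. It has $\II\geq-1$ on $S^2\times S^4$, and $\II>\mu$ on $S^1$ for some $\mu>0$. Give $Z$ the metric of Lemma \ref{cap} for these $\ell$ and $\mu$. The sum of the second fundamental forms is positive, so Theorem \ref{glue} attaches $Z$. Doing this for each component gives a metric on $M$ with $\Ric>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sixteen}]
Necessity follows from \cite{Li}, since $\hat A(M\#\Sigma)=\hat A(M)$. For sufficiency, apply Theorem \ref{lift} a) to the action of Theorem \ref{top16} and the round metric on $S^{13}$.
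\end{proof}

\begin{proof}[Proof of the Crowley--Wraith conjecture in dimension $8k$]
For $k=1,2$, positive scalar curvature gives $\hat A=0$ and the two theorems apply. Let $k\geq3$. The Witten genus is the evaluation on $[M]$ of $\exp\sum_ic_iE_{2i}s_i$. Here $c_i\neq0$, $s_i$ is the $i$th Newton polynomial in the Pontryagin classes, and $E_{2i}=1-(4i/B_{2i})q+\cdots$ is the Eisenstein series \cite{HBJ}. Only $s_k$ and $s_{2k}$ can be nonzero, so the genus equals
\[c_{2k}E_{4k}\,s_{2k}[M]+\tfrac12c_k^2E_{2k}^2\,s_k^2[M].\]
Since $|B_{2k}|<|B_{4k}|$ for $k\geq3$, the series $E_{4k}$ and $E_{2k}^2$ are linearly independent. So if the genus vanishes, then so do $p_k^2[M]$ and the signature.

The intersection form is even in these dimensions, so it has a hyperbolic basis in which $p_k$ is a multiple of one basis vector. By \cite{Wa}, $M$ is then, up to a homotopy sphere, a connected sum of linear $S^{4k}$ bundles over $S^{4k}$. These admit $\Ric>0$ by \cite[Theorem B]{Bu} and \cite[Theorem B]{Re}.
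\end{proof}

\section{Metric and connection}\label{mandc}

It remains to prove Theorem \ref{lift}. Let $F$ be the fixed set, $l=\dim F\geq1$, $m=\dim X$ and $g_F=g|_F$. Identify a neighborhood of $F$ in $E$ with its normal bundle $\nu$, which has fiber $\K^2$ and structure group $U(2)$ or $Sp(2)$. A neighborhood of $F$ in $X$ is then the vector bundle $\nu/G$ with fiber $\R^{n+1}$. Let $r$ be its fiber norm, so that $r=|x|^2$ on $\nu$. By uniqueness of tubular neighborhoods, we may pull back $g$ by a diffeomorphism supported near $F$ and assume that, along $F$, the fibers are $g$-orthogonal to $F$ and $g$ induces the norm $r$ on them.

\subsection{Connection}
Fix a connection on $\nu$ compatible with the structure group. Together with the standard connection of the Hopf bundle $S^{2n-1}\to S^n$ in each fiber, it gives a principal connection on $E\setminus F$ near $F$. Extend this to all of $E\setminus F$, so that it is the product connection near $\partial E$.

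Near $F$ we use metrics
\begin{equation}\label{ansatz}
w(t)^2g_F+\tau,\qquad\tau=dt^2+g_{h(t),k(t)},
\end{equation}
where $w^2g_F$ is placed on the horizontal spaces of $\nu$ and $\tau$ on the fibers. Here $t$ is a radial coordinate and $g_{h,k}$ is the connection metric on the Hopf bundle. We also allow $k=0$, which gives a metric on $\nu/G$. For a vector $U$ tangent to a fiber, let $U_h$ and $U_k$ be its components along the base and the fiber of the Hopf bundle.

\begin{lem}\label{formula}
There is a constant $C$, depending only on $g_F$ and the connection on $\nu$, such that the following holds wherever $h,k\leq1$ and $\frac12\leq w\leq2$. For $Y$ a unit horizontal vector and $U$ tangent to a fiber,
\begin{align*}
\Ric(U,U)&\geq\Ric_\tau(U,U)-l\,\nabla^2w(U,U)/w,\\
\Ric(Y,Y)&\geq-\Delta w/w-(l-1)|dw|^2/w^2-C,\\
|\Ric(Y,U)|&\leq C(h|U_h|+k|U_k|).
\end{align*}
Derivatives of $w$ are taken with respect to $\tau$.
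\end{lem}

\begin{proof}
Write the metric as $dt^2+g_t$. Each $g_t$ is a connection metric on a sphere bundle over $F$ with totally geodesic fibers. The shape operator of a level set is a constant multiple of the identity on each of the distributions scaled by $w$, $h$ and $k$. Each of these distributions has zero mean curvature. So the shape operator is divergence free with constant trace, and $\Ric(\partial_t,\cdot)$ vanishes on the level sets.

The other components consist of $\Ric(g_t)$ and terms depending only on $w,h,k$; see \cite[Lemma 2.1]{Re}. Hence the Ricci tensor differs from that of the untwisted warped product \cite[9.106]{Be} only by the O'Neill terms of the bundle over $F$ \cite[9.36]{Be}. The vertical O'Neill term is nonnegative and the horizontal one is bounded. The mixed term is the inner product of $U$ with the Killing field of a bounded element of the Lie algebra of the structure group. The two components of such a field have lengths $O(h)$ and $O(k)$.
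\end{proof}

Set $\Lambda=C+2$. We will always take $w=c-\Lambda\Phi$, where $c$ is close to 1, $\nabla^2\Phi\geq0$ and $\Delta\Phi\geq2$. Wherever $h$, $k$, $\Phi$ and $|d\Phi|$ are small, Lemma \ref{formula} then gives
\begin{equation}\label{diag}
\Ric(Y,Y)\geq1,\qquad\Ric(U,U)\geq(\Ric_\tau+\nabla^2\Phi)(U,U).
\end{equation}

\subsection{The metric on the orbit space}
On $\nu/G$ consider
\[g_0=(1-\Lambda r^2)^2g_F+dr^2+h_0(r)^2g_{S^n},\]
where $h_0=r$ if $G=S^1$ and $h_0=\sin r$ if $G=S^3$. By \eqref{diag} and Lemma \ref{formula}, $\Ric(g_0)>0$ near $F$. Along $F$ the metrics $g_0$ and $g$ agree, but their first derivatives need not.

\begin{lem}\label{normal}
$X$ has a metric with $\Ric>0$ which equals $g$ outside a small neighborhood of $F$ and is a constant multiple of $g_0$ near $F$.
\end{lem}

\begin{proof}
Let $\zeta$ be a cutoff function equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Set $g_s=\zeta(r/s)g_0+(1-\zeta(r/s))g$. Since $g-g_0=O(r)$, the tensor $g_s-g_0$ and its first two derivatives are $O(r)$, $O(1)$ and $O(1/r)$, uniformly in $s$. So $\Ric(g_s)\geq-C_1/r$ for $s\leq r\leq2s$, and $\Ric(g_s)>0$ elsewhere. With respect to $g_s$ we also have, uniformly,
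\[|dr|=1+O(r),\qquad\nabla^2r\geq-O(1),\qquad\Delta r=n/r+O(1).\]

We remove the negative curvature by a conformal change. Let $\Psi(r)$ satisfy $\Psi'=\beta(r)r^{-1/m}$ on $[0,r_0]$, where $\beta$ is nondecreasing, vanishes near 0, and equals 1 for $r\geq s$. Then $\Psi''\geq-\Psi'/(mr)$. For $0<\gamma\leq1$,
\begin{align*}
\Ric(e^{-2\gamma\Psi}g_s)-\Ric(g_s)&\geq\gamma\big((m-2)\nabla^2\Psi+\Delta\Psi\,g_s\big)-(m-2)\gamma^2|d\Psi|^2g_s\\
&\geq\frac{\gamma\Psi'}{r}\Big(n-\frac{m-1}{m}-O(r^{1-1/m})\Big)g_s\ \geq\ \frac{\gamma\Psi'}{r}\,g_s.
\end{align*}
The last step uses $n\geq2$ and holds for a small $r_0$ independent of $s$ and $\gamma$.

On $r\geq r_0$, let $\Psi$ be a fixed smooth extension, independent of $s$, which vanishes for $r\geq2r_0$. Choose $\gamma$ so small that $e^{-2\gamma\Psi}g$ has $\Ric>0$ on $r\geq r_0$. Then choose $s<r_0/2$ so small that $\gamma(2s)^{-1/m}>C_1$. The metric $e^{-2\gamma\Psi}g_s$ has the required properties.
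\end{proof}

The conclusions of Theorem \ref{lift} are invariant under scaling. So from now on we assume that $g=g_0$ near $F$.

\subsection{Curvature for $G=S^3$}
Fix a small $\rho$. We assemble $E$ from three pieces.

The first is the principal bundle over $X\setminus\{r<\rho\}$, with the connection metric whose fibers have radius $\delta$. It has $\Ric>0$ for small $\delta$ \cite[9.70]{Be}. Near its boundary it has the form \eqref{ansatz} with $t=r$, $h=\sin r$, $k=\delta$ and $w=1-\Lambda r^2$.

The second is $S(\nu)\times[t_0,t_1]$, where $\tau$ is the Hopf neck of Lemma \ref{neck} with $b=2a=1/7$, and $w=c_1-\Lambda t^2$. The third is the disc bundle of $\nu$, where $\tau$ is the flat ball of radius $bt_0$ and $w=c_2-\Lambda t^2$, with $t$ the distance to the center. The constants $c_1,c_2$ are chosen so that the boundary metrics match.

On the last two pieces $\Phi=t^2$ is convex, $\Delta\Phi\geq2$, and $\Ric_\tau+\nabla^2\Phi\geq\tau$. For the neck this follows from Lemma \ref{neck} a). Since $h,k,t\leq\rho$, \eqref{diag} and Lemma \ref{formula} give $\Ric>0$ once $\rho$ is small, independently of $\delta$.

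At each seam the second fundamental forms are diagonal. In the directions scaled by $h$, $k$ and $w$, their sums at the outer seam are
\[h'/h-\cot\rho,\qquad k'/k,\qquad2\Lambda(\rho-t_1)/w.\]
At the inner seam they are at least
\[\frac1{bt_0}-\frac1{t_0},\qquad\frac1{bt_0}-\frac1{t_0},\qquad2\Lambda(1-b)t_0/w.\]
All of these are positive, so Theorem \ref{glue} completes this case.

\subsection{Curvature for $G=S^1$}
A circle has no curvature of its own, so we will make its length a superharmonic function.

\begin{lem}\label{sub}
There is a smooth function $u$ on $X\setminus F$ with $\Delta u>0$ which equals $1/r$ near $F$. It is constant on $\partial X$ and has negative outward derivative there.
\end{lem}

\begin{proof}
For the metric $g_0$ we have $\Delta(1/r)=2l\Lambda/(r(1-\Lambda r^2))>0$. Fix a small $r_1$. On the connected manifold $X\setminus\{r<r_1\}$, solve $\Delta v=c$ with $v=1$ on $\{r=r_1\}$ and $v=0$ on $\partial X$. For $c=0$ the outward derivative on $\partial X$ is negative by the Hopf lemma. So this remains true for a small $c>0$, which we fix. Extend $v$ smoothly across $r=r_1$.

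For small $\gamma>0$, the function $1/r_1+\gamma(v-1)$ is less than $1/r$ just inside $r=r_1$ and greater than $1/r$ just outside. Join the two functions there by a regularized maximum, which preserves strict subharmonicity.
\end{proof}

Let $\theta$ be the connection form, normalized to have integral $4\pi$ over each orbit, and let $V=1+\epsilon u$. Near $F$ we use \eqref{ansatz} with
\[\tau=V(dr^2+r^2g_{S^2})+\epsilon^2V^{-1}\theta^2,\qquad w=1-\Lambda\Phi,\qquad\Phi=r^2+2\epsilon r.\]
Here $V=1+\epsilon/r$, so $\tau$ is the Taub--NUT metric, which is smooth and Ricci flat on $\mathbb C^2$ \cite{GH}. Its radii are given by
\[h^2=r(r+\epsilon),\qquad k^2=\frac{4\epsilon^2r}{r+\epsilon}.\]
Since $dt=V^{1/2}dr$, we have $d\Phi/dt=2h$. The eigenvalues of $\nabla^2\Phi$ are therefore
\[2\frac{dh}{dt}=\frac{2r+\epsilon}{r+\epsilon}\quad\text{(three times)},\qquad\frac{2h}{k}\frac{dk}{dt}=\frac{\epsilon}{r+\epsilon}\quad\text{(along the orbit)}.\]

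Suppose $r,\epsilon\leq\rho$ with $\rho$ small. Then \eqref{diag} gives $\Ric(Y,Y)\geq1$ and
\[\Ric(U,U)\geq Q(U):=|U-U_k|^2+\frac{\epsilon}{r+\epsilon}|U_k|^2.\]
Also $h^2\leq2\rho^2$ and $k^2\leq4\rho^2\epsilon/(r+\epsilon)$, so Lemma \ref{formula} gives $\Ric(Y,U)^2\leq6C^2\rho^2Q(U)$. Fix $\rho$ so small that $6C^2\rho^2\leq\frac14$, and that $g=g_0$ and $u=1/r$ on $r\leq2\rho$. Then $\Ric>0$ on $r\leq\rho$ for every $\epsilon\leq\rho$. The estimate extends to $r=0$ by continuity.

Over $X'=X\setminus\{r<\rho\}$ we continue the metric as
\[g_\epsilon+f^2\theta^2,\qquad f=\epsilon V^{-1/2}.\]
Here $g_\epsilon$ interpolates, by a fixed cutoff function on $\rho\leq r\leq2\rho$, between $w^2g_F+V(dr^2+r^2g_{S^2})$ and $g$. On the compact manifold $X'$ we have $g_\epsilon=g+O(\epsilon)$ in $C^2$, and $d\theta$ does not depend on $\epsilon$. Let $e$ be the unit vector along the orbit and $Y$ a unit vector orthogonal to it. The curvature formulas for a circle bundle \cite[9.36]{Be} give
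\begin{align*}
\Ric(e,e)&=-\Delta_{g_\epsilon}f/f+O(\epsilon^2)=\tfrac{\epsilon}{2}\Delta_gu+O(\epsilon^2),\\
\Ric(e,Y)&=O(\epsilon),\\
\Ric(Y,Y)&=\Ric_g(Y,Y)+O(\epsilon).
\end{align*}
The product of the diagonal terms is at least a positive multiple of $\epsilon$, while the square of the mixed term is $O(\epsilon^2)$. So $\Ric>0$ for small $\epsilon$.

Finally, near $\partial E$ the connection is the product connection and $g_\epsilon=g$, and $f$ is constant on $\partial E$. So $\partial E$ is a Riemannian product. Its second fundamental form is the direct sum of that of $g$ and, in the circle direction, the outward derivative of $\log f$. That derivative is positive by Lemma \ref{sub}. This completes the proof of Theorem \ref{lift}. \qed

\begin{thebibliography}{HNW}
\bibitem[AB]{AB} M. Atiyah and J. Berndt, \emph{Projective planes, Severi varieties and spheres}, Surveys in Differential Geometry VIII (2003), 1--27.
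\bibitem[Be]{Be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem[BNS]{BNS} E. Bru\`e, A. Naber and D. Semola, \emph{Compact manifolds with unbounded nilpotent fundamental groups and positive Ricci curvature}, arXiv:2504.09603.
\bibitem[Bu]{Bu} B. Burdick, \emph{Ricci-positive metrics on connected sums of projective spaces}, Differential Geom. Appl. 62 (2019), 212--233.
\bibitem[BWW]{BWW} B. Botvinnik, M. Walsh and D. Wraith, \emph{Homotopy groups of the observer moduli space of Ricci positive metrics}, Geom. Topol. 23 (2019), 3003--3040.
\bibitem[CW]{CW} D. Crowley and D. Wraith, \emph{Positive Ricci curvature on highly connected manifolds}, J. Differential Geom. 106 (2017), 187--243; arXiv:1404.7446.
\bibitem[EK]{EK} J. Eells and N. Kuiper, \emph{An invariant for certain smooth manifolds}, Ann. Mat. Pura Appl. 60 (1962), 93--110.
\bibitem[Fo]{Fo} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. 112 (2019), 79--120.
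\bibitem[GH]{GH} G. Gibbons and S. Hawking, \emph{Gravitational multi-instantons}, Phys. Lett. B 78 (1978), 430--432.
\bibitem[Gi]{Gi} V. Giambalvo, \emph{On $\langle8\rangle$-cobordism}, Illinois J. Math. 15 (1971), 533--541.
\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.
\bibitem[Go]{Go} M. J. Goodman, \emph{Moduli spaces of Ricci positive metrics in dimension five}, arXiv preprint, 2020.
\bibitem[GPT]{GPT} P. Gilkey, J. Park and W. Tuschmann, \emph{Invariant metrics of positive Ricci curvature on principal bundles}, Math. Z. 227 (1998), 455--463.
\bibitem[Ha]{Ha} A. Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es dans vari\'et\'es}, Comment. Math. Helv. 36 (1961), 47--82.
\bibitem[HBJ]{HBJ} F. Hirzebruch, T. Berger and R. Jung, \emph{Manifolds and modular forms}, Vieweg, 1992.
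\bibitem[HH]{HH} G. H\"ohn and P. H\"ohn, \emph{The kernel of the $\hat A$-genus in rational spin bordism is generated by Ricci-positive manifolds}, arXiv:2606.19505.
\bibitem[HNW]{HNW} E. Hupp, A. Naber and K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, Geom. Topol. 29 (2025).
\bibitem[HR]{HR} M. Hovey and D. Ravenel, \emph{The 7-connected cobordism ring at $p=3$}, Trans. Amer. Math. Soc. 347 (1995), 3473--3502.
\bibitem[KM]{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963), 504--537.
\bibitem[Li]{Li} A. Lichnerowicz, \emph{Spineurs harmoniques}, C. R. Acad. Sci. Paris 257 (1963), 7--9.
\bibitem[Mi]{Mi} J. Milnor, \emph{Spin structures on manifolds}, Enseign. Math. 9 (1963), 198--203.
\bibitem[Na]{Na} J. Nash, \emph{Positive Ricci curvature on fibre bundles}, J. Differential Geom. 14 (1979), 241--254.
\bibitem[No]{No} R. Norman, \emph{Dehn's lemma for certain 4-manifolds}, Invent. Math. 7 (1969), 143--147.
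\bibitem[Pe]{Pe} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in Comparison Geometry, MSRI Publ. 30 (1997), 157--163.
\bibitem[Re]{Re} P. Reiser, \emph{Positive Ricci curvature on connected sums of fibre bundles}, arXiv:2406.02274.
\bibitem[Sm]{Sm} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962), 387--399.
\bibitem[St]{St} S. Stolz, \emph{Simply connected manifolds of positive scalar curvature}, Ann. of Math. 136 (1992), 511--540.
\bibitem[SW]{SW} C. Searle and F. Wilhelm, \emph{How to lift positive Ricci curvature}, Geom. Topol. 19 (2015), 1409--1475.
\bibitem[SY]{SY} J.-P. Sha and D. Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. 33 (1991), 127--137.
\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Classification of $(n-1)$-connected $2n$-manifolds}, Ann. of Math. 75 (1962), 163--189.
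\bibitem[Wr]{Wr} D. Wraith, \emph{Exotic spheres with positive Ricci curvature}, J. Differential Geom. 45 (1997), 638--649.
\end{thebibliography}

\end{document}
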